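\documentclass[12pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\perm}{perm}
\DeclareMathOperator{\uc}{uc}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\chr}{char}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Quantum dimensions and the Ulrich complexity of the permanent}
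\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The supertrace of the grading on a matrix factorisation is a twisted form of its quantum dimension. When it is non-zero, it forces the factorisation to be large.

We use this to show that for even~$n$ the rank of every Ulrich module on the $n\times n$ permanent is divisible by $2^{n-2}$. Hence the Ulrich complexity of the permanent is not polynomially bounded. Bl\"aser, Eisenbud and Schreyer had derived this from Valiant's conjecture and asked for an unconditional proof. We also prove the Buchweitz-Greuel-Schreyer conjecture for Ulrich modules on hypersurfaces of even degree in characteristic zero, and we show that the singular locus of the permanent has codimension exactly~$2n$.
\end{abstract}

\tableofcontents

\section{Introduction and summary}\label{sec:intro}

Fix an algebraically closed field~$k$, the standard graded ring $S=k[x_1,\dots,x_\nu]$, and a non-zero form $f\in S$ of degree $d\geqslant 2$. We write $\Sing(f)\subset k^\nu$ for the common zeros of~$f$ and its partial derivatives, and $s=s(f)$ for the codimension of this cone. If $s\geqslant 3$, then~$f$ is irreducible.

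A \textsl{linear factorisation} of~$f$ is a pair of $N\times N$ matrices $A,B$ over~$S$, with $N\geqslant 1$, such that
\begin{equation}
AB=BA=f\cdot 1
\end{equation}
and all entries of~$A$ are linear forms. For irreducible~$f$ the determinant of~$A$ is a scalar multiple of a power~$f^r$, so that $N=rd$. The cokernel of~$A$ is then an \textsl{Ulrich module} of rank~$r$ over $S/(f)$, and we call~$r$ the \textsl{rank} of the factorisation. Linear factorisations always exist~\cite{HUB}. The least possible rank is the \textsl{Ulrich complexity} $\uc(f)$.

Bl\"aser, Eisenbud and Schreyer~\cite{BES} introduced this number with a view to the permanent
\begin{equation}
\perm_n=\sum_{\sigma\in S_n}x_{1\sigma(1)}\cdots x_{n\sigma(n)}\,.
\end{equation}
They observed that Valiant's conjecture~\cite{Valiant} would force $\uc(\perm_n)$ to outgrow every polynomial. They posed the problem of proving exponential growth directly, the expected lower bound being $2^{n-2}$. We prove this bound for every even~$n$.

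The method has a parallel in the work of Carqueville, Ros Camacho and Runkel on orbifold equivalence~\cite{CRR}. They attach to a matrix factorisation~$X$ two multiplicative supertraces, its quantum dimensions. From the non-vanishing of these numbers, and from the finiteness of the composite $X^\dagger\otimes X$, they draw structural conclusions. Here the supertrace of the grading plays a similar role. The results are stated in the next two subsections and proved in Section~\ref{sec:proofs}. Section~\ref{sec:LG} returns to the relation with~\cite{CRR}.

\subsection{Twisted quantum dimensions}\label{subsec:qdim}

A \textsl{graded matrix factorisation}~$X$ of~$f$ consists of graded free $S$-modules $X^0,X^1$ of finite rank and degree-preserving maps
\begin{equation}
\delta^1\colon X^1\longrightarrow X^0\,,\qquad \delta^0\colon X^0(-d)\longrightarrow X^1
\end{equation}
whose two composites are multiplication by~$f$. The common rank of $X^0$ and~$X^1$ is the \textsl{size} of~$X$. The same definition with~$0$ in place of~$f$, and with~$d$ unchanged, gives \textsl{factorisations of zero}. These are two-periodic complexes and have cohomology modules $H^0,H^1$.

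For $F=\bigoplus_iS(-a_i)$ put $[F]=\sum_it^{a_i}\in\Z[t^{\pm1}]$.

\begin{definition}
The \textsl{twisted quantum dimension} of~$X$ is
\begin{equation}
\dim_t(X)=[X^0]-[X^1]\ \in\ \Lambda_d:=\Z[t]/(t^d-1)\,.
\end{equation}
\end{definition}

We may substitute $t^{-1}$, or any complex $d$-th root of unity, for~$t$. A linear factorisation has $X^0=S^N$ and $X^1=S(-1)^N$, hence
\begin{equation}\label{eq:lindim}
\dim_t(X)=N(1-t)\,.
\end{equation}
In particular its twisted quantum dimension is non-zero at every root of unity other than~$1$.

\begin{proposition}\label{prop:div}
Let~$X$ be a graded matrix factorisation of~$f$.
\begin{enumerate}
\item[(i)] The product $\dim_t(X)\cdot\dim_{t^{-1}}(X)$ is divisible by $(1-t)^s$ in~$\Lambda_d$.
\item[(ii)] Suppose that~$f$ vanishes on a linear subspace $U\subset k^\nu$, and that $U\cap\Sing(f)$ has codimension at least~$c$ in~$U$. Then $\dim_t(X)$ is divisible by $(1-t)^c$ in~$\Lambda_d$.
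\end{enumerate}
\end{proposition}

Buchweitz, Greuel and Schreyer~\cite{BGS} conjectured that, for $s\geqslant3$, a non-trivial matrix factorisation of~$f$ satisfies
\begin{equation}\label{eq:BGS}
\text{size}\ \geqslant\ 2^{\lfloor (s-1)/2\rfloor}\,,\qquad
\text{rank of the cokernel}\ \geqslant\ 2^{\lfloor (s-3)/2\rfloor}\,.
\end{equation}
Both bounds are attained by quadrics. The first one follows as soon as a single twisted quantum dimension is non-zero:

\begin{corollary}\label{cor:size}
Let~$d$ be even and let~$X$ be a graded matrix factorisation of~$f$ with $\dim_{-1}(X)\neq0$. Then~$X$ has size at least $2^{\lfloor (s-1)/2\rfloor}$.
\end{corollary}

\subsection{Ulrich complexity}\label{subsec:uc}

For linear factorisations, using all of~$\Lambda_d$ gives more precise information.

\begin{theorem}\label{thm:ulrich}
Assume $s\geqslant3$. Let~$r$ be the rank of a linear factorisation of~$f$, and let~$p$ be a prime dividing~$d$.
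\begin{enumerate}
\item[(i)] $r^2d$ is divisible by $p^{\lfloor (s-3)/(p-1)\rfloor}$.
\item[(ii)] If $U$ and $c\geqslant2$ are as in Proposition~\ref{prop:div}\,(ii), then~$r$ is divisible by $p^{\lfloor (c-2)/(p-1)\rfloor}$.
\item[(iii)] If $\chr k=0$, then~$r$ is divisible by $p^{\lfloor (s-3)/(2p-2)\rfloor}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:BGS}
\begin{enumerate}
\item[(i)] Let~$d$ be even and $s\geqslant3$. Every linear factorisation of~$f$ satisfies the first inequality in~\eqref{eq:BGS}. It also satisfies the second one if $\chr k=0$ or if $d\equiv2\bmod4$.
\item[(ii)] For each fixed degree $d\geqslant2$, the Ulrich complexity of a smooth projective hypersurface of degree~$d$ grows at least exponentially with its dimension.
\end{enumerate}
\end{corollary}

To apply this to the permanent we need the size of its singular locus. Determining it is a problem that goes back to von zur Gathen~\cite{vzG}.

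\begin{theorem}\label{thm:sing}
If $\chr k\neq2$ and $n\geqslant2$, then $s(\perm_n)=2n$.
\end{theorem}

In characteristic~$2$ the permanent is the determinant, which has $s=4$ and Ulrich complexity~$1$. In all other characteristics we obtain our main result.

\begin{theorem}\label{thm:main}
Let $\chr k\neq2$ and $n\geqslant2$. The rank of every linear factorisation of $\perm_n$ is divisible by
\begin{equation}
\prod_{p\mid n}p^{\lfloor (n-2)/(p-1)\rfloor}\,,
\end{equation}
where the product is over primes. In particular
\begin{equation}
\uc(\perm_n)\geqslant2^{n-2}\qquad\text{for all even }n\,.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:growth}
Let $\chr k\neq2$. For every composite~$n$ we have
\begin{equation}
\uc(\perm_n)\ \geqslant\ \prod_{p\mid n}p^{\,n/p}\ \geqslant\ 2^{\sqrt n}\,.
\end{equation}
Moreover, there is no constant~$C$ such that $\uc(\perm_n)\leqslant C^n$ for all~$n$.
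\end{corollary}

\begin{remark}\label{rem:intro}
\begin{enumerate}
\item[(i)] Exponential lower bounds were known for quadrics~\cite{BGS,BES}, and Erman~\cite{Erman} proved the conjecture~\eqref{eq:BGS} for suitably generic forms of given degree and strength. The bounds known to us that apply to all forms, or to all smooth hypersurfaces, grow at most linearly in~$s$; see~\cite{Bruns,BES,LR}.

\item[(ii)] Two zero rows show that $s(\perm_n)\leqslant2n$. Von zur Gathen~\cite{vzG} proved $s(\perm_n)\geqslant5$ for $n\geqslant3$, the value $s(\perm_4)=8$ was computed in~\cite{ABV}, and the general lower bound was improved in~\cite{BCMV}. These lower bounds do not grow with~$n$.

\item[(iii)] Some ingredients have well-known precedents. Avramov and Buchweitz~\cite{AB} bound Betti numbers of graded modules by evaluating Hilbert numerators at roots of unity. Eisenbud and Schreyer~\cite{ES} use integrality of Euler characteristics to constrain the ranks of Ulrich bundles on Veronese varieties. The identity behind Proposition~\ref{prop:div} is an integral form of the twisted part of the index formula for matrix factorisations~\cite{Walcher,PV}. We prove it directly.

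\item[(iv)] We do not obtain the bound $2^{n-2}$ for all odd~$n$. For prime~$n$, Theorem~\ref{thm:main} says nothing. The conjecture~\eqref{eq:BGS} is also not settled here for general non-linear factorisations or in odd degree.
\end{enumerate}
\end{remark}

\section{Proofs}\label{sec:proofs}

Section~\ref{subsec:MF} proves the claims of Section~\ref{subsec:qdim}. Sections~\ref{subsec:linear} and~\ref{subsec:perm} treat general linear factorisations and the permanent, respectively.

\subsection{Matrix factorisations}\label{subsec:MF}

We write $h(M)=\sum_j\dim_k(M_j)\,t^j$ for the Hilbert series of a finitely generated graded module~$M$.

\begin{lemma}\label{lem:index}
Let~$F$ be a graded factorisation of zero over a polynomial ring in~$c$ variables, and assume that $H^0$ and~$H^1$ are finite-dimensional. Then
\begin{equation}\label{eq:index}
\dim_t(F)=(1-t)^c\,\big(h(H^0)-h(H^1)\big)\quad\text{in }\Lambda_d\,.
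\end{equation}
\end{lemma}

\begin{proof}
Put $I^0=\im\delta^1\subset F^0$ and $I^1=\im\delta^0\subset F^1$, and grade $H^i$ as a subquotient of~$F^i$. Then
\begin{equation}
h(F^0)=h(I^0)+h(H^0)+t^{-d}h(I^1)\,,\qquad h(F^1)=h(I^1)+h(H^1)+h(I^0)\,.
\end{equation}
Subtract the two equations and multiply by $(1-t)^c$. Since $(1-t)^ch(F^i)=[F^i]$, this gives
\begin{equation}
[F^0]-[F^1]=(1-t)^c\big(h(H^0)-h(H^1)\big)+(t^{-d}-1)\,(1-t)^ch(I^1)\,.
\end{equation}
By Hilbert's theorem $(1-t)^ch(I^1)$ lies in $\Z[t^{\pm1}]$. Hence the last term vanishes in~$\Lambda_d$.
\end{proof}

Let~$X$ be a graded matrix factorisation of~$f$, and let $\delta=\big(\begin{smallmatrix}0&\delta^1\\ \delta^0&0\end{smallmatrix}\big)$, so that $\delta^2=f\cdot1$. With $\eta=\big(\begin{smallmatrix}0&\delta^1\\0&0\end{smallmatrix}\big)$ we have
\begin{equation}\label{eq:homotopy}
f\cdot1=\delta\eta+\eta\delta\,,\qquad \partial_if\cdot1=\delta\,(\partial_i\delta)+(\partial_i\delta)\,\delta\,.
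\end{equation}

We write $X^\dagger\otimes X$ for $\End_S(X^0\oplus X^1)$ with the differential $\alpha\mapsto\delta\alpha-(-1)^{|\alpha|}\alpha\delta$. It is a graded factorisation of zero, with even and odd parts
\begin{equation}
\Hom(X^0,X^0)\oplus\Hom(X^1,X^1)\,,\qquad \Hom(X^0,X^1)\oplus\Hom\!\big(X^1,X^0(-d)\big)\,.
\end{equation}
The class of $\Hom(F,F')$ is $[F](t^{-1})\cdot[F'](t)$, and $t^d=1$ in~$\Lambda_d$. Therefore
\begin{equation}\label{eq:mult}
\dim_t(X^\dagger\otimes X)=\dim_{t^{-1}}(X)\cdot\dim_t(X)\,.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:div}]
(i) A general linear subspace $L\subset k^\nu$ of dimension~$s$ meets the cone $\Sing(f)$ only in the origin. Let~$F$ be the restriction of $X^\dagger\otimes X$ to~$L$. Restriction does not change the twisted quantum dimension.

Composing with the homotopies in~\eqref{eq:homotopy} shows that~$f$ and all $\partial_if$ act null-homotopically on $X^\dagger\otimes X$, and hence on~$F$. So the cohomology of~$F$ is a finitely generated module supported on $L\cap\Sing(f)=\{0\}$, and it is finite-dimensional. Now combine Lemma~\ref{lem:index} with~\eqref{eq:mult}.

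(ii) Choose a linear subspace $L\subset U$ of dimension~$c$ with $L\cap\Sing(f)=\{0\}$. As~$f$ vanishes on~$L$, the restriction of~$X$ to~$L$ is a factorisation of zero. By~\eqref{eq:homotopy} its cohomology is annihilated by the restrictions of all the $\partial_if$, so it is finite-dimensional. Apply Lemma~\ref{lem:index}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:size}]
Setting $t=-1$ in Proposition~\ref{prop:div}\,(i) shows that $2^s$ divides $\dim_{-1}(X)^2$. Hence the non-zero integer $\dim_{-1}(X)$ is divisible by $2^{\lceil s/2\rceil}$. Its absolute value is at most twice the size of~$X$, and $\lceil s/2\rceil-1=\lfloor(s-1)/2\rfloor$.
\end{proof}

\subsection{Linear factorisations}\label{subsec:linear}

Put $u=1-t$ and define $\phi\in\Q[u]$ by
\begin{equation}\label{eq:phi}
1-t^d=d\,u\,\phi(u)\,,\qquad\text{so that}\qquad \phi(u)=\sum_{j=0}^{d-1}\frac{(-1)^j}{j+1}\binom{d-1}{j}u^j\,.
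\end{equation}
Since $\phi(0)=1$, we can expand $1/\phi$ in $\Q[[u]]$. All three parts of Theorem~\ref{thm:ulrich} come from the denominators of this series.

\begin{lemma}\label{lem:denominators}
Let~$p$ be a prime dividing~$d$, and let $R\in\Z$. If the coefficients of $u^0,\dots,u^m$ in $R/\phi(u)$ are integers, then~$R$ is divisible by $p^{\lfloor m/(p-1)\rfloor}$.
\end{lemma}

\begin{proof}
Let~$v_p$ be the $p$-adic valuation. We have $v_p(j+1)\leqslant j/(p-1)$, with equality only for $j=0$ and $j=p-1$. Also $\binom{d-1}{p-1}\equiv(-1)^{p-1}\bmod p$, because $p\mid d$.

Adjoin to~$\Q_p$ an element~$\pi$ with $\pi^{p-1}=p$. By these two facts, $\phi(\pi z)$ has coefficients in $\Z_p[\pi]$, and it reduces modulo~$\pi$ to $1+\varepsilon z^{p-1}$ with $\varepsilon\neq0$. Therefore
\begin{equation}
1/\phi(\pi z)\equiv\sum_{i\geqslant0}(-\varepsilon)^iz^{i(p-1)}\mod\pi\,.
\end{equation}
It follows that the coefficient of $u^{i(p-1)}$ in $1/\phi(u)$ has valuation exactly~$-i$. Take $i=\lfloor m/(p-1)\rfloor$.
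\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ulrich}]
Let $(A,B)$ be the factorisation, of size $N=rd$.

(i) By~\eqref{eq:lindim} the product in Proposition~\ref{prop:div}\,(i) is $-t^{-1}N^2u^2$, and~$t$ is a unit in~$\Lambda_d$. So there are $H,Q\in\Z[u]$ with
\begin{equation}
N^2u^2=u^sH+d\,u\,\phi\,Q\,.
\end{equation}
Dividing by $d\,u\,\phi$ gives $r^2d\,u/\phi\equiv Q\bmod u^{s-1}$ in $\Q[[u]]$. Thus the coefficients of $u^0,\dots,u^{s-3}$ in $r^2d/\phi$ are integers, and Lemma~\ref{lem:denominators} applies.

(ii) Proposition~\ref{prop:div}\,(ii) provides $H,Q\in\Z[u]$ with $Nu=u^cH+d\,u\,\phi\,Q$. Hence $r/\phi\equiv Q\bmod u^{c-1}$, and Lemma~\ref{lem:denominators} applies with $m=c-2$.

(iii) Here we replace the linear subspace of part~(ii) by a topological one. The coefficients of $f$, $A$ and~$B$ generate a field which embeds in~$\C$, so we may assume $k=\C$. By Bertini's theorem,~$f$ cuts out a smooth hypersurface $Y\subset\PP^{s-1}$ in a general linear subspace of dimension~$s$ of~$\C^\nu$.

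By~\eqref{eq:homotopy}, the two-periodic complex defined by $A$ and~$B$ is locally contractible on~$Y$. So the cokernel~$E$ of~$A$ is a vector bundle on~$Y$, and there is an exact sequence
\begin{equation}
0\longrightarrow E(-d)\longrightarrow\cO_Y(-1)^N\longrightarrow\cO_Y^N\longrightarrow E\longrightarrow0\,.
\end{equation}
Let~$\xi$ be the hyperplane class, and substitute $t=\mathrm e^{-\xi}$, so that $u=1-\mathrm e^{-\xi}$. Taking Chern characters gives $(1-t^d)\ch(E)=Nu$. By~\eqref{eq:phi} this means that
\begin{equation}\label{eq:ch}
\xi\cdot\big(\ch(E)-r/\phi(u)\big)=0\quad\text{in }H^*(Y,\Q)\,.
\end{equation}

Put $m=\lfloor(s-3)/2\rfloor$. The Lefschetz hyperplane theorem says that $\pi_j(\PP^{s-1},Y)=0$ for $j\leqslant s-2$; see~\cite[\S\,7]{Milnor}. It has two consequences.
\begin{itemize}
\item[-] For $i\leqslant m$ we have $H^{2i}(Y,\Q)=\Q\,\xi^i$, and $\xi^{i+1}\neq0$ because $i+1\leqslant\dim Y$. By~\eqref{eq:ch}, the classes $\ch(E)$ and $r/\phi(u)$ therefore agree in degrees at most~$2m$.
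\item[-] A linear embedding $\PP^m\to\PP^{s-1}$ is homotopic to a continuous map $g\colon\PP^m\to Y$. Under~$g$ the class~$\xi$ pulls back to the hyperplane class.
\end{itemize}
Together they give $\ch(g^*E)=r/\phi(u)$ in $H^*(\PP^m,\Q)=\Q[u]/(u^{m+1})$. The topological K-group of~$\PP^m$ is generated by powers of the tautological line bundle, so its image under the Chern character is $\Z[u]/(u^{m+1})$. Thus Lemma~\ref{lem:denominators} applies with $R=r$. Finally, $\lfloor m/(p-1)\rfloor=\lfloor(s-3)/(2p-2)\rfloor$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:BGS}]
(i) A linear factorisation has $\dim_{-1}(X)=2N\neq0$, so the size bound is Corollary~\ref{cor:size}. In characteristic zero the rank bound is Theorem~\ref{thm:ulrich}\,(iii) with $p=2$. If $d\equiv2\bmod4$, then Theorem~\ref{thm:ulrich}\,(i) gives $2v_2(r)\geqslant s-4$, and hence $v_2(r)\geqslant\lfloor(s-3)/2\rfloor$.

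(ii) A smooth projective hypersurface of dimension $e\geqslant1$ has $s=e+2$. For any prime $p\mid d$, Theorem~\ref{thm:ulrich}\,(i) gives $r^2\geqslant p^{\lfloor(e-1)/(p-1)\rfloor}/d$.
\end{proof}

\subsection{The permanent}\label{subsec:perm}

From now on $\chr k\neq2$. Let $\Sigma_n=\Sing(\perm_n)$. This is the set of $n\times n$ matrices all of whose subpermanents of order $n-1$ vanish. Let~$\Theta_n$ be the set of $n\times n$ matrices all of whose subpermanents of order $n-2$ vanish. The empty permanent is~$1$, so $\Theta_2=\emptyset$.

\begin{lemma}\label{lem:theta}
Let $m\geqslant3$. If $\dim\Sigma_m\leqslant m^2-2m$, then $\dim\Theta_m\leqslant m^2-2m-2$.
\end{lemma}

\begin{proof}
Let~$Y$ be an irreducible component of~$\Theta_m$, and let~$Y_i$ be the closure of its image under the map that forgets row~$i$. Take a point of~$Y_i$ and insert an arbitrary $i$-th row. The result lies in~$\Sigma_m$: expand a subpermanent of order $m-1$ along row~$i$ if it involves that row, and along any row otherwise. Hence $\dim Y_i\leqslant m^2-3m$.

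Choose a transcendence basis of the function field of~$Y$ among the matrix entries. Some row~$i$ contains at most $(\dim Y)/m$ of its elements. The remaining elements are algebraically independent functions on~$Y_i$, so $\frac{m-1}{m}\dim Y\leqslant m^2-3m$. This gives
\begin{equation}
\dim Y\leqslant\frac{m^2(m-3)}{m-1}=m^2-2m-2-\frac{2}{m-1}\,,
\end{equation}
as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Matrices with two zero rows lie in~$\Sigma_n$, so $\dim\Sigma_n\geqslant n^2-2n$. We prove the opposite inequality by induction, starting from $\Sigma_2=\{0\}$. Let $n=m+1\geqslant3$, and let $Z\neq\{0\}$ be an irreducible component of~$\Sigma_n$. We must show that $\dim Z\leqslant n^2-2n=m^2-1$.

\medskip\noindent\textsl{Step 1: a point of~$Z$.}
Write an $n\times n$ matrix in block form as $\big(\begin{smallmatrix}M&w\\ b&a\end{smallmatrix}\big)$, with~$M$ of size $m\times m$. After permuting rows and columns we may assume that~$a$ does not vanish identically on~$Z$. The torus which rescales rows and columns is connected and preserves~$\Sigma_n$, so it preserves~$Z$. Scaling the first~$m$ rows and columns to zero, we find that~$Z$ contains a point with $M=0$, $w=0$, $b=0$ and $a=a_0\neq0$.

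\medskip\noindent\textsl{Step 2: equations on~$Z$.}
Let $P_{il}(M)$ be the permanent of~$M$ with row~$i$ and column~$l$ deleted. Let $T_{ij,lh}(M)$ be the permanent of~$M$ with rows $i,j$ and columns $l,h$ deleted, and put $T_{ij,lh}=0$ if $i=j$ or $l=h$. Then $T_{ij,lh}$ is symmetric in $i,j$ and symmetric in $l,h$, and it is the derivative of~$P_{il}$ with respect to the entry $(j,h)$. We have
\begin{equation}
\perm_n=a\,\perm_m(M)+\sum_{i,l}w_ib_lP_{il}(M)\,.
\end{equation}
Differentiating, we see that on~$Z$, for all $j$ and~$h$,
\begin{equation}\label{eq:crit}
\sum_iw_iP_{ih}=0\,,\qquad\sum_lb_lP_{jl}=0\,,\qquad aP_{jh}+\sum_{i,l}w_ib_lT_{ij,lh}=0\,.
\end{equation}

Now consider the polynomial
\begin{equation}
G_M(w,b)=\sum_{i<j}\ \sum_{l<h}T_{ij,lh}(M)\,w_iw_jb_lb_h\,.
\end{equation}
Multiply the third equation of~\eqref{eq:crit} by~$w_j$, sum over~$j$, and use the first equation. The result is
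\begin{equation}
0=\sum_{i,j,l}w_iw_jb_lT_{ij,lh}=2\,\frac{\partial G_M}{\partial b_h}\,.
\end{equation}
Multiplying instead by~$b_h$, summing over~$h$ and using the second equation gives $2\,\partial G_M/\partial w_j=0$. Also $2G_M=\sum_hb_h\,\partial G_M/\partial b_h$. Since $\chr k\neq2$, we conclude that
\begin{equation}\label{eq:G}
G_M=\frac{\partial G_M}{\partial w_j}=\frac{\partial G_M}{\partial b_h}=0\quad\text{on }Z\,.
\end{equation}

\medskip\noindent\textsl{Step 3: degeneration.}
Let~$\widetilde Z$ be the closure of
\begin{equation}
\big\{(M,w,b,a,\epsilon)\ \big|\ \epsilon\neq0\,,\ (M,\epsilon w,\epsilon b,a)\in Z\big\}\,.
\end{equation}
It is irreducible of dimension $\dim Z+1$, and by Step~1 it contains the point $(0,0,0,a_0,0)$. Let~$Z_0$ be an irreducible component of $\widetilde Z\cap\{\epsilon=0\}$ through this point. By Krull's principal ideal theorem, $\dim Z_0=\dim Z$.

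The equations~\eqref{eq:G} are homogeneous in $(w,b)$, so they hold on~$Z_0$. The third equation of~\eqref{eq:crit} becomes $aP_{jh}=0$ at $\epsilon=0$. As~$a$ is not identically zero on~$Z_0$, all $P_{jh}$ vanish there. Hence~$Z_0$ is contained in
\begin{equation}
W=\big\{(M,w,b,a)\ \big|\ M\in\Sigma_m\text{ and \eqref{eq:G} holds}\big\}\,.
\end{equation}

\medskip\noindent\textsl{Step 4: the dimension of~$W$.}
Suppose first that $M\notin\Theta_m$. Then~$G_M$ is a non-zero polynomial in $(w,b)$ which has degree at most one in each variable. So it is squarefree, and the solutions of~\eqref{eq:G} have codimension at least~$2$ in~$k^{2m}$. By the induction hypothesis, this part of~$W$ has dimension at most
\begin{equation}
(m^2-2m)+(2m-2)+1=m^2-1\,.
\end{equation}
The part of~$W$ with $M\in\Theta_m$ is empty if $m=2$. For $m\geqslant3$, Lemma~\ref{lem:theta} bounds its dimension by
\begin{equation}
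(m^2-2m-2)+2m+1=m^2-1\,.
\end{equation}
Thus $\dim Z\leqslant\dim W\leqslant m^2-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The form $\perm_n$ has degree~$n$, and $s=2n\geqslant4$ by Theorem~\ref{thm:sing}. It vanishes on the subspace~$U$ of matrices whose last row is zero. Since $\dim U=n^2-n$ and $\dim\Sigma_n=n^2-2n$, the intersection $U\cap\Sigma_n$ has codimension at least~$n$ in~$U$. Apply Theorem~\ref{thm:ulrich}\,(ii) with $c=n$ to each prime $p\mid n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
If~$n$ is composite and $p\mid n$, then $n/p\geqslant2$. Hence $n-2\geqslant(p-1)\,n/p$, and the exponent of~$p$ in Theorem~\ref{thm:main} is at least $n/p$. This proves the first inequality. The second holds because~$n$ has a prime factor $p\leqslant\sqrt n$.

For the last claim, let~$n$ be the product of the first $j\geqslant2$ primes. Then $\frac1n\log\uc(\perm_n)\geqslant\sum_{p\mid n}(\log p)/p$, and this sum tends to infinity with~$j$.
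\end{proof}

\section{Comparison to Landau-Ginzburg models}\label{sec:LG}

This section explains how $\dim_t$ is related to the quantum dimensions of~\cite{CRR}, and how far the resulting bounds are from being sharp. None of the proofs above depend on it.

\subsubsection*{Comparison of quantum dimensions}

Let $k=\C$ and let~$f$ have an isolated singularity. A factorisation~$X$ of~$f$ is a defect between the trivial Landau-Ginzburg model and the model with potential~$f$. In~\cite{CM,CRR} its quantum dimensions are computed from the supertrace of $\partial_1\delta\cdots\partial_\nu\delta$, and one of them involves a residue with respect to the partial derivatives of~$f$.

A $d$-th root of unity $\zeta\neq1$ defines a symmetry $x\mapsto\zeta x$ of~$f$ which fixes only the origin. In the sector twisted by this symmetry no derivatives of~$\delta$ remain, and the residue is replaced by division by $(1-\zeta)^\nu$; see~\cite{Walcher,PV}. Indeed, \eqref{eq:index} and~\eqref{eq:mult} give
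\begin{equation}\label{eq:cardy}
\dim_\zeta(X)\cdot\frac{\dim_{\zeta^{-1}}(X)}{(1-\zeta)^\nu}=\str\big(\zeta\,\big|\,H(X^\dagger\otimes X)\big)\,.
\end{equation}
The two factors on the left take the roles of the two quantum dimensions. The right-hand side is an algebraic integer, because $X^\dagger\otimes X$ has finite-dimensional cohomology. If the factors are non-zero, the denominator has to be cancelled, and this is the source of the exponential bounds.

As an illustration, take $\zeta=\mathrm e^{2\pi\mathrm i/d}$ and the size-one factorisation~$X$ of $x^d-y^d$ with $\delta^1=\prod_{l=0}^{j-1}(x-\zeta^ly)$. Then $\dim_t(X)=1-t^j$, so
\begin{equation}
\frac{\dim_\zeta(X)}{1-\zeta}=1+\zeta+\dots+\zeta^{j-1}\,.
\end{equation}
This is the left quantum dimension of the permutation factorisation $P_{\{0,\dots,j-1\}}$ as listed in~\cite{CRR}.

\subsubsection*{Comparison with known factorisations}

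In characteristic zero the Fermat form of degree~$d$ in $2m\geqslant4$ variables is a sum of~$m$ products of linear forms. The construction of~\cite{HUB} gives it a linear factorisation of size $d^{m-1}$, hence of rank $d^{m-2}$. So for fixed~$d$ the exponential growth in Corollary~\ref{cor:BGS}\,(ii) is of the correct type. For $d\equiv2\bmod4$ the same example attains the power of~$2$ in Theorem~\ref{thm:ulrich}\,(iii). The generic determinant ($s=4$, $r=1$) and the generic Pfaffian ($s=6$, $r=2$) attain the rank bound of Corollary~\ref{cor:BGS}\,(i) in every even degree.

Equation~\eqref{eq:cardy} also shows where the method stops. The number $1-\zeta$ is a unit unless the order of~$\zeta$ is a prime power, and for prime order~$p$ it takes $p-1$ such factors to produce one factor of~$p$. For $\perm_n$ with~$n$ prime, the codimension~$2n$ is too small for this to constrain the rank. That case will need a different argument.

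\end{document}
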